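\documentclass[11pt, reqno]{amsart}

\usepackage[OT2, T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[in]{fullpage}
\usepackage{parskip}
\usepackage{enumitem}
\usepackage{hyperref}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
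\newcommand{\ra}{\rightarrow}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\fppf}{\mathrm{fppf}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Nm}{Nm}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{eg}[subsection]{Example}
\newtheorem*{rems}{Remarks}
\newtheoremstyle{para}{11pt}{3pt}{}{}{\bfseries}{}{.5em}{\thmnumber{#2.}\thmnote{~#3.}}
\theoremstyle{para}
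\newtheorem{pp}[subsection]{}
\numberwithin{equation}{subsection}
\setlist[enumerate,1]{label={\upshape(\alph*)}}

\begin{document}
\title{Shafarevich--Tate groups of generic Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G10; Secondary 11G30, 11F80, 14D05, 14G12}
\keywords{Jacobian, Shafarevich--Tate group, Cassels--Tate pairing, Galois representation, fppf cohomology}

\begin{abstract}
For a large prime $p$, elements of order $p$ in Shafarevich--Tate groups over $\bQ$ have been constructed by means of $p$-isogenies, extra endomorphisms, or restriction of scalars. Flynn and Shnidman left open whether such elements exist for generic abelian varieties. We show that they do. More precisely, over every number field, every finite abelian group with a nondegenerate alternating pairing is an orthogonal direct summand of the Shafarevich--Tate group of a Jacobian whose adelic Galois image is as large as possible. For $(\bZ/n\bZ)^{2r}$ with $n \ge 3$, dimension $4r(n-1)$ suffices. The torsors come from covers of the projective line that have many fibers containing a given cyclic field. We express their Cassels--Tate pairing in terms of congruences between these fibers, and this lets us prescribe the pairing with no information about Mordell--Weil ranks or $L$-functions.
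\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety over a number field $K$. For a prime $p$, the $p$-torsion of the Shafarevich--Tate group $\Sha(A)$ is the part of the $p$-Selmer group that rational points do not account for:
\[
0 \ra A(K)/pA(K) \ra \Sel_p A \ra \Sha(A)[p] \ra 0.
\]
By a theorem of \v{C}esnavi\v{c}ius \cite[Thm.~1.1]{Ces16}, for $p$ outside an explicit finite set the middle term is the flat cohomology group $H^1_\fppf(\cO_K, \cA[p])$, where $\cA$ is the N\'{e}ron model, and it depends only on the Galois module $A[p]$. This leaves open how large $\Sha(A)[p]$ can be. The heuristics of \cite{Del01} and \cite{BKLPR15} predict that, already for elliptic curves, the Cassels--Tate pairing imposes the only constraint on $\Sha(A)[p^\infty]$, and that large groups occur with no special reason.

The known constructions that work for every $p$ do rely on a special reason. One is a field extension whose degree grows with $p$, followed by restriction of scalars, see \cite{Klo05} and \cite{CS10}. The other, which goes back to Cassels \cite{Cas64}, is an isogeny whose kernel is a proper submodule of $A[p]$. Shnidman and Weiss \cite{SW22} used isogenies to find, for every $p$, absolutely simple $A$ over $\bQ$ with $\Sha(A)[p] \neq 0$, and Flynn and Shnidman \cite{FS23} made $\Sha(A)[p]$ arbitrarily large. In both works $A[p]$ is reducible and $A_{\ov{\bQ}}$ has many endomorphisms. In \cite[\S1.1]{FS23}, Flynn and Shnidman leave open the existence of elements of order $p$ in $\Sha(A)$ for \emph{generic} $A$, that is, for $A$ with Mumford--Tate group $\GSp_{2g}$ and irreducible $A[p]$. Examples with a surjective mod $p$ representation are also asked for in \cite{FL26}. We answer the question of Flynn and Shnidman, for all primes at once, with the following theorem.

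\begin{thm} \label{main}
Fix a number field $K$, an integer $n \ge 3$, a finite abelian group $M$ that is killed by $n$ and generated by $r \ge 1$ elements, and an odd integer $d > 4r$. There are infinitely many pairwise nonisomorphic $K$-curves of genus
\[
g = (n-1)(d-1)
\]
that have a $K$-point and whose Jacobian $J$ has all of the following properties.
\begin{enumerate}
\item \label{main-a} {\upshape (Proposition \ref{assemble}.)} There is a decomposition
\[
\Sha(J) \cong \left(M \oplus \Hom(M, \bQ/\bZ)\right) \oplus \Sha'
\]
that is orthogonal for the Cassels--Tate pairing. On the first summand this pairing is the standard nondegenerate alternating one.

\item \label{main-b} {\upshape (Proposition \ref{image}.)} The image of $\Gal(\ov{K}/K) \ra \GSp_{2g}(\wh{\bZ})$ given by the torsion of $J$ contains $\Sp_{2g}(\wh{\bZ})$. If $K = \bQ$, then it is the entire $\GSp_{2g}(\wh{\bZ})$.

\item \label{main-c} {\upshape (Propositions \ref{assemble} and \ref{flat}.)} The reduction of $J$ is good at every $v \mid n$. If $\cJ$ is the N\'{e}ron model, then every element of the first summand in \ref{main-a} lifts to
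\[
\Sel_n J \cap H^1_\fppf(\cO_K, \cJ[n]).
\]
\end{enumerate}
Thus, every finite abelian group is a direct summand of the Shafarevich--Tate group of a Jacobian over $K$ with maximal Galois image.
\end{thm}

\begin{cor}
For every prime $p$ and every $r \ge 1$, there are infinitely many principally polarized abelian varieties $A$ over $\bQ$ with
\[
\dim_{\bF_p} \Sha(A)[p] \ge 2r
\]
that have Mumford--Tate group $\GSp_{2g}$, a surjective mod $p$ representation, and good reduction at $p$. One may require that $A$ be alone in its isogeny class and, for odd $p$, that $\dim A = 4r(p-1)$.
\end{cor}

\begin{proof}
Take $M = (\bZ/p\bZ)^r$, $d = 4r + 1$, and $n = p$ (or $n = 4$ if $p = 2$). The Mumford--Tate group contains the connected $\ell$-adic monodromy group, so \ref{main-b} makes it $\GSp_{2g}$. Also by \ref{main-b}, the only finite $\bQ$-subgroups of $J$ are the $J[m]$.
\end{proof}

\begin{rems} \hfill
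\end{rems}

\begin{pp}
The dimension in Theorem \ref{main} grows with both $n$ and $r$, whereas in \cite{FS23} it depends only on $p$. We do not obtain unboundedness in a fixed dimension. In particular, we do not settle whether every prime divides $\#\Sha(E)$ for some elliptic curve $E$ over $\bQ$, nor the unboundedness questions for class groups discussed in \cite[\S1]{Ces16}.
\end{pp}

\begin{pp}
For the Jacobian of a curve with a rational point the Cassels--Tate pairing is alternating, so \ref{main-a} realizes every finite nondegenerate summand that is allowed. We have no control over $\Sha'$, and we do not use its finiteness.
\end{pp}

\begin{pp}
We do not control the local Tamagawa factors either, so $\Sel_n J$ may differ from $H^1_\fppf(\cO_K, \cJ[n])$. By \ref{main-c}, our classes do not arise from this difference.
\end{pp}

\begin{pp}
The proof produces a family over an affine space with geometric monodromy $\Sp_{2g}(\bZ)$ such that \ref{main-a} holds for \emph{every} smooth member in a congruence class of integral parameters. Maximal monodromy alone therefore does not force a distribution of Shafarevich--Tate groups of the kind predicted in \cite{BKLPR15}.
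\end{pp}

\begin{pp}
Our torsors are split by a cyclic extension $L/K$ and come from points of $J(L)$ of trace zero. This source of torsors is classical: see \cite{LT58}, and see \cite{Ste04} for its use in constructing elements of $\Sha$. The associated Brauer classes on the curve are cyclic algebras of the kind familiar from Ch\^{a}telet surfaces. The issue is to make the torsors locally trivial and globally nontrivial, and for the latter we use the Cassels--Tate pairing, as in \cite{Cas64} and in Fisher's appendix to \cite{FS23}. The new ingredients are the curves and the formula of Proposition \ref{local}. This formula weights intersection numbers by elements of $\Gal(L/K)$, which is reminiscent of the derived heights of \cite{BD94}. The monodromy computation follows the method of \cite{Bea86}.
\end{pp}

\begin{eg} \label{example}
The mechanism is already visible for $K = \bQ$ and $n = 3$. Let $H \in \bZ[x, t]$ have degree $\le 2$ in $x$ and degree $\le 1$ in $t$, with the coefficient of $x^2t$ equal to $1$, and set
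\[
F = x^3 - 7x^2 + 14x - 7 + t(t-8)\left((t-1)x - 2x^2 - 2\right) + t(t-1)(t-7)(t-8)H.
\]
For general $H$, the equation $F = 0$ defines a smooth curve of genus $8$ in $\bP^1 \times \bP^1$. Whenever it does, $(\bZ/3\bZ)^2$ is a direct summand of the Shafarevich--Tate group of its Jacobian.

To see why, let $\theta = \zeta_7 + \zeta_7^{-1} - 2$, and let $\sigma\colon \zeta_7 \mapsto \zeta_7^2$. At $t = 0, 8, 1, 7$, the cubic $F(x, t)$ is the minimal polynomial of
\[
-\theta, \qquad -\theta, \qquad \theta, \qquad 3\theta - 2\sigma\theta,
\]
respectively, so these four fibers are the spectrum of the same cyclic field. The pairs of fibers $(0, 7)$ and $(1, 8)$ give two torsors. The fibers over $1$ and $7$ coincide modulo $2$ and modulo $3$, but the two resulting identifications differ by $\sigma$. This discrepancy makes the Cassels--Tate pairing of the two torsors equal to $\pm 1/3$. The details are in \S\ref{verify}.
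\end{eg}

\begin{pp}[The contents of the paper]
In \S\ref{torsors} we introduce the curves and the torsors, and we write their Cassels--Tate pairing as a sum of explicit local terms. These terms are evaluated in \S\ref{local-terms}. In \S\ref{global} we choose curves over finitely many completions and approximate them by a global one, which proves Theorem \ref{main}~\ref{main-a}. The proof is completed in \S\ref{final}. Appendix \ref{divisors} records facts about divisors on integral models, and Appendix \ref{monodromy} computes the monodromy of our family.
\end{pp}

\begin{pp}[Conventions]
We set $\Gamma = \Gal(\ov{K}/K)$ and fix embeddings $\ov{K} \subset \ov{K}_v$, which give decomposition groups $\Gamma_v \subset \Gamma$. For a finite place $v$, we write $\cO_v$, $\fm_v$, $\bF_v$ for the ring of integers of $K_v$, its maximal ideal, and its residue field. The normalized valuation of the maximal unramified extension $K_v^\nr$ is also called $v$. Cochains are continuous and inhomogeneous, and $\partial$ is their coboundary. Cup products of $1$-cochains are given by $(A \cup A')_{\tau, \tau'} = (A_\tau, \tau A'_{\tau'})$. The representative of $\mu \in \bQ/\bZ$ in $[0, 1)$ is $\{\mu\}$. For a profinite group $\Pi$, we identify $\Hom(\Pi, \bQ/\bZ)$ with $H^2(\Pi, \bZ)$ by $\chi \mapsto \partial\{\chi\}$.
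\end{pp}

\section{Torsors attached to cyclic fibers} \label{torsors}

In this section and the next, we fix integers $n \ge 3$ and $d \ge 5$ and a cyclic extension $L/K$ of degree $n$ with Galois group $G$. Characters $\chi\colon G \ra \bQ/\bZ$ are also viewed as characters of $\Gamma$.

\begin{pp}[The curves] \label{curves}
Let $\cF$ be the affine space over $\bZ$ that parametrizes the polynomials
\[
F = x^n + \sum_{0 \le a < n,\ 0 \le b \le d} c_{a, b}\, x^a t^b \qquad \text{with} \qquad c_{n-1, d} = 1.
\]
For a ring $R$ and an $F \in \cF(R)$, the bihomogenization of $F$ in bidegree $(n, d)$ cuts out an $R$-flat curve $C_F \subset \bP^1_R \times \bP^1_R$. In the coordinates $y = 1/x$ and $s = 1/t$, its equation is
\[
s^d + y + y \cdot (\text{terms without a constant part}) = 0.
\]
Hence $C_F$ meets the line $x = \infty$ only along the section $Q = (\infty, \infty)$, and it is smooth along $Q$. A smooth $C_F$ over a field is geometrically connected of genus $(n-1)(d-1)$, and $t\colon C_F \ra \bP^1$ has degree $n$.
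\end{pp}

\begin{lemma} \label{integral}
Over an algebraically closed field, $C_F$ is integral unless it contains a line $x = \xi$ with $\xi \neq \infty$.
\end{lemma}

\begin{proof}
Any other irreducible component meets the line $x = \infty$, so it passes through the smooth point $Q$.
\end{proof}

\begin{pp}[Labelings] \label{labelings}
A \emph{$\chi$-labeling} of a finite $\Gamma$-set $Y$ is a map $\lambda\colon Y \ra \chi(G)$ with
\[
\lambda(\tau P) = \lambda(P) + \chi(\tau) \qquad \text{for $\tau \in \Gamma$ and $P \in Y$.}
\]
It determines a $\bZ[Y]$-valued $1$-cochain $A$ and an element $D \in \bQ[Y]$:
\[
A_\tau = \sum_{P \,:\, \{\lambda(P)\} < \{\chi(\tau)\}} P \qquad \text{and} \qquad D = \sum_{P} \{\lambda(P)\}\, P.
\]
Given two characters $\chi$ and $\chi'$, and any finite set $Y$ with two maps $\lambda, \lambda'\colon Y \ra \bQ/\bZ$, we define a $\bZ$-valued $2$-cochain on $G$ by
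\[
e_Y(\tau, \tau') = \#\left\{ P \in Y \;:\; \{\lambda(P)\} < \{\chi(\tau)\} \ \text{ and } \ \{\lambda'(P) - \chi'(\tau)\} < \{\chi'(\tau')\} \right\}.
\]
It depends only on the multiset of the pairs $(\lambda(P), \lambda'(P))$. We write $e_G$ for the cochain obtained from $(Y, \lambda, \lambda') = (G, \chi, \chi')$.
\end{pp}

\begin{lemma} \label{cochains}
Let $Y$ be a finite $\Gamma$-set with a $\chi$-labeling $\lambda$, and set $[Y] = \sum_{P \in Y} P$.
\begin{enumerate}
\item \label{cochains-a} One has $A = \partial D + \{\chi\} \cdot [Y]$. In particular,
\[
\deg A_\tau = \#Y \cdot \{\chi(\tau)\} \qquad \text{and} \qquad \partial A = \partial\{\chi\} \cdot [Y].
\]
\item \label{cochains-b} If $\lambda'$ is a $\chi'$-labeling of $Y$, then $\partial e_Y = \#Y \cdot \left(\partial\{\chi\} \cup \{\chi'\} - \{\chi\} \cup \partial\{\chi'\}\right)$.
\end{enumerate}
\end{lemma}

\begin{proof} \hfill
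\begin{enumerate}
\item The coefficient of $P$ in $\tau D - D + \{\chi(\tau)\}[Y]$ is $\{\lambda(P) - \chi(\tau)\} - \{\lambda(P)\} + \{\chi(\tau)\}$. This is $1$ if $\{\lambda(P)\} < \{\chi(\tau)\}$ and $0$ otherwise.
\item For the pairing on $\bZ[Y]$ that makes $Y$ an orthonormal basis, $e_Y = A \cup A'$. Thus, $\partial e_Y = \partial A \cup A' - A \cup \partial A'$, and \ref{cochains-a} applies. \qedhere
\end{enumerate}
\end{proof}

\begin{pp}[Marked pairs and their torsors] \label{marked}
Let $F \in \cF(K)$ be such that $C = C_F$ is smooth, and let $J$ be the Jacobian of $C$. A \emph{marked pair} consists of
\begin{itemize}
\item a character $\chi$ of $G$, of order $m$, which cuts out a subfield $L_\chi \subset L$;
\item distinct $t^+, t^- \in \cO_K$ for which the polynomials $F(x, t^\pm)$ are separable;
\item monic $u^\pm \in L_\chi[x]$ of degree $n/m$ with $F(x, t^\pm) = \Nm_{L_\chi/K}(u^\pm)$.
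\end{itemize}
The fibers $Y^\pm \subset C(\ov{K})$ over $t^\pm$ have $n$ points each. They carry $\chi$-labelings: set $\lambda(P) = \chi(\tau)$ if $x(P)$ is a root of $\tau u^\pm$. With the resulting $A^\pm$ and $D^\pm$, we put
\[
\fa = A^+ - A^-, \qquad \fd = D^+ - D^-, \qquad f = \frac{t - t^+}{t - t^-}.
\]
The divisors $\fa_\tau$ and $m\fd$ are defined over $L$. They have degree $0$, because each label occurs $n/m$ times in each fiber. By Lemma \ref{cochains},
\begin{equation} \label{a-d}
\fa = \partial \fd + \{\chi\} \cdot \dv f \qquad \text{and} \qquad \partial \fa = \partial\{\chi\} \cdot \dv f.
\end{equation}
Since $\partial\{\chi\}$ is $\bZ$-valued, the divisor classes of the $\fa_\tau$ form a cocycle $\alpha\colon G \ra J(L)$. We let
\[
a \in H^1(K, J)
\]
be its class. Multiplying the first equality in \eqref{a-d} by $m$ shows that $ma = 0$.
\end{pp}

\begin{pp}[The Cassels--Tate pairing] \label{CT}
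We use the Albanese--Picard description of the pairing from \cite[\S12.1]{PS99}. Its sign, which depends on conventions, will play no role. For a degree $0$ divisor $E$ and a function $h$ whose divisor is disjoint from $E$, set
\[
(\dv h, E) = (E, \dv h) = h(E).
\]
This is consistent by Weil reciprocity. In cochain formulas we write $\ov{K}^\times$ additively.

Let $a, a' \in \Sha(J)$ be represented by $1$-cochains $\fa, \fa'$ of degree $0$ divisors such that all the conjugates of the $\fa_\tau$ are disjoint from all the $\fa'_{\tau'}$. Choose a $\ov{K}^\times$-valued $2$-cochain $\epsilon$ on $\Gamma$ with
\begin{equation} \label{eps}
\partial \epsilon = \partial \fa \cup \fa' - \fa \cup \partial \fa'.
\end{equation}
For each place $v$, choose a degree $0$ divisor $\fb_v$ over $\ov{K}_v$, disjoint from the conjugates of the $\fa'_{\tau'}$, such that $\fa - \partial \fb_v$ takes principal values on $\Gamma_v$. Then
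\begin{equation} \label{gamma}
\gamma_v = (\fa - \partial \fb_v) \cup \fa' - \fb_v \cup \partial \fa' - \epsilon
\end{equation}
is a $2$-cocycle on $\Gamma_v$, and
\[
\langle a, a' \rangle = \sum_v \inv_v(\gamma_v).
\]
Since $Q \in C(K)$, the principal polarization comes from a $K$-rational divisor, so the pairing is alternating by a theorem of Tate \cite[Thm.~3.3]{Tat63}.
\end{pp}

The global ingredient of this formula is $\epsilon$. For marked pairs it can be written down, and it does not depend on $F$.

\begin{prop} \label{epsilon}
Let $\fa$ and $\fa'$ come from marked pairs $(\chi, t^\pm, u^\pm)$ and $(\chi', t'^\pm, u'^\pm)$ for which the four elements $t^\pm, t'^\pm$ are distinct. Then \eqref{eps} holds with
\[
\epsilon = \rho^{\,e_G}, \qquad \text{where} \qquad \rho = \frac{(t^+ - t'^+)(t^- - t'^-)}{(t^+ - t'^-)(t^- - t'^+)} \in K^\times.
\]
\end{prop}

\begin{proof}
We have $\rho = f(t'^+)/f(t'^-) = f'(t^+)/f'(t^-)$. The functions $f$ and $f'$ are constant on the fibers of $t$, so Lemma \ref{cochains}~\ref{cochains-a} gives
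\[
f(\fa'_\tau) = \rho^{\,n\{\chi'(\tau)\}} \qquad \text{and} \qquad f'(\fa_\tau) = \rho^{\,n\{\chi(\tau)\}},
\]
and the same values on the conjugates of these divisors. By \eqref{a-d}, the right side of \eqref{eps} is therefore $\rho$ raised to the power $n(\partial\{\chi\} \cup \{\chi'\} - \{\chi\} \cup \partial\{\chi'\})$. Since $\#G = n$, this exponent is $\partial e_G$ by Lemma \ref{cochains}~\ref{cochains-b}.
\end{proof}

\section{Local terms of the Cassels--Tate pairing} \label{local-terms}

We keep the two marked pairs and the cochain $\epsilon$ of Proposition \ref{epsilon}. For three kinds of places $v$, we show that $a$ and $a'$ vanish over $K_v$ and we compute $\inv_v(\gamma_v)$.

\begin{pp}[Admissible places] \label{admissible}
We say that $F$ is \emph{admissible} at a finite place $v$ if $F \in \cF(\cO_v)$ and the special fiber of the $\cO_v$-curve $\cC$ defined by $F$ is geometrically integral and is smooth at all the points above the reductions of the marked values of $t$. In this case the divisors supported on the marked fibers are good in the sense of \S\ref{good}, and we set $\cP = \Pic^0_{\cC/\cO_v}$.

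Suppose in addition that $t^{\eps} \equiv t'^{\eps'} \bmod \fm_v$ for some signs $\eps$ and $\eps'$, and that $F(x, t^\eps)$ is separable modulo $\fm_v$. Reduction then identifies both $Y^\eps$ and $Y'^{\eps'}$ with the set $Y_v^{\eps, \eps'}$ of roots of $F(x, t^\eps)$ in $\ov{\bF}_v$. Thus, $Y_v^{\eps, \eps'}$ inherits both labelings $\lambda$ and $\lambda'$.
\end{pp}

\begin{prop} \label{local}
In each of the following cases, $a$ and $a'$ vanish in $H^1(K_v, J)$, and $\fb_v$ may be chosen so that $\inv_v(\gamma_v)$ is as indicated.
\begin{enumerate}
\item \label{local-a} If $v$ splits completely in $L$, then $\inv_v(\gamma_v) = 0$.

\item \label{local-b} Suppose that $v$ is finite and unramified in $L$, that $F$ is admissible at $v$, and that $F(x, t^\eps)$ is separable modulo $\fm_v$ whenever $t^{\eps} \equiv t'^{\eps'} \bmod \fm_v$. Then
\[
z_v = \sum_{\eps, \eps' \,:\, t^\eps \equiv t'^{\eps'}} \eps\eps' \cdot v(t^\eps - t'^{\eps'}) \cdot \left(e_{Y_v^{\eps, \eps'}} - e_G\right)
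\]
is a $2$-cocycle on $\Gal(K_v^\nr/K_v)$, and $\inv_v(\gamma_v)$ is the value at $\Frob_v$ of the corresponding character.

\item \label{local-c} Suppose that $v \nmid n\infty$ is totally ramified in $L$, that $F$ is admissible at $v$, and that
\[
t^+ \equiv t^- \not\equiv t'^+ \equiv t'^- \qquad \text{and} \qquad F(x, t^+) \equiv F(x, t'^+) \equiv x^n \quad \bmod \fm_v.
\]
Then $\inv_v(\gamma_v) = 0$.
\end{enumerate}
\end{prop}

\begin{proof}
The hypotheses are symmetric, so for the vanishing it suffices to treat $a$. In \ref{local-b} and \ref{local-c}, we let $W$ be the finite set of points of the special fiber that lie above the marked values.
\begin{enumerate}
\item Both $\fa$ and $e_G$ vanish on $\Gamma_v$, so $\fb_v = 0$ gives $\gamma_v = 0$.

\item The restriction of $\alpha$ to $\Gamma_v$ is an unramified cocycle with values in $\cP(\cO_v^\nr)$. By Lemma \ref{vanishing}~\ref{vanishing-a}, it equals $\partial \beta_v$ for some $\beta_v \in \cP(\cO_v^\nr)$. By Lemma \ref{moving}~\ref{moving-a}, $\beta_v$ is the class of a good divisor $\fb_v$ over $K_v^\nr$ whose closure avoids $W$. The closures of its conjugates then avoid $W$, too. With this choice, $\gamma_v$ is a cocycle on $\Gal(K_v^\nr/K_v)$ with values in $(K_v^\nr)^\times$. Its invariant is therefore the value at $\Frob_v$ of the character that corresponds to $v(\gamma_v)$, and it remains to show that $v(\gamma_v) = z_v$.

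By Lemma \ref{moving}~\ref{moving-b}, the valuations of the first two terms of \eqref{gamma} are intersection numbers, to which $\fb_v$ does not contribute. Hence
\[
v(\gamma_v)_{\tau, \tau'} = (\fa_\tau \cdot \tau\fa'_{\tau'}) - v(\rho)\, e_G(\tau, \tau').
\]
Points $P \in Y^\eps$ and $P' \in Y'^{\eps'}$ can only meet if $t^\eps \equiv t'^{\eps'}$. In this case they are defined over $K_v^\nr$ and $t\colon \cC \ra \bP^1$ is \'{e}tale at their reductions. Thus, $(P \cdot P')$ is $v(t^\eps - t'^{\eps'})$ if the reductions agree, and is $0$ otherwise. Summing over $P$ and $P'$ gives
\[
(\fa_\tau \cdot \tau\fa'_{\tau'}) = \sum_{\eps, \eps' \,:\, t^\eps \equiv t'^{\eps'}} \eps\eps' \cdot v(t^\eps - t'^{\eps'}) \cdot e_{Y_v^{\eps, \eps'}}(\tau, \tau').
\]
Since $v(\rho) = \sum \eps\eps' \cdot v(t^\eps - t'^{\eps'})$, the claim follows.

\item Let $w$ be the place of $L$ above $v$. Each $\fa_\tau$ has degree $0$, and its support reduces to the single smooth point $(0, t^+)$. Hence $\alpha$ takes values in $\Ker(\cP(\cO_w) \ra \cP(\bF_w))$. By Lemma \ref{vanishing}~\ref{vanishing-b}, $\alpha = \partial\beta_v$ for some $\beta_v \in \cP(\cO_w)$. We represent $\beta_v$ by a good divisor $\fb_v$ over $L_w$ whose closure avoids $W$, so that $\gamma_v$ is a cocycle on $G$ with values in $L_w^\times$.

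All three terms of \eqref{gamma} take values in $1 + \fm_w$. For the first, this is Lemma \ref{moving}~\ref{moving-c} applied to the point $(0, t'^+)$. For the second and the third, it holds because
\[
f' = 1 + \frac{t'^- - t'^+}{t - t'^-}
\]
reduces to $1$ at every point that does not reduce into the fiber over $t'^-$, and $\rho = f'(t^+)/f'(t^-)$. Since $v \nmid n$, the group $1 + \fm_w$ is uniquely $n$-divisible, so $H^2(G, 1 + \fm_w) = 0$. \qedhere
\end{enumerate}
\end{proof}

The next lemma evaluates the only nonzero summands of $z_v$ that we will meet.

\begin{lemma} \label{shift}
Suppose that $\chi = \chi'$ has order $m$. Let $Y$ be a set whose multiset of pairs of labels consists of $n/m - 1$ copies of $\{(\mu, \mu)\}_{\mu \in \chi(G)}$ and one copy of $\{(\mu, \mu + 1/m)\}_{\mu \in \chi(G)}$. Then $e_Y - e_G$ is a cocycle, and its class in $H^2(G, \bZ)$ is $-\chi$.
\end{lemma}

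\begin{proof}
For $i = 0, 1$, let $e_i$ be the cochain of the $\Gamma$-set $\chi(G)$ with the labelings $\mu \mapsto \mu$ and $\mu \mapsto \mu + i/m$. Then $e_Y - e_G = e_1 - e_0$, which is a cocycle on $G/\Ker \chi$ by Lemma \ref{cochains}~\ref{cochains-b}. Let $\phi$ be the generator of this quotient with $\chi(\phi) = 1/m$. The character that corresponds to a $\bZ$-valued cocycle $z$ sends $\phi$ to $\frac{1}{m}\sum_{j = 0}^{m-1} z(\phi^j, \phi)$. By definition, $e_i(\phi^j, \phi)$ is $1$ if $\{(j - i)/m\} < j/m$ and $0$ otherwise. The sum is therefore $0$ for $e_0$ and $m - 1$ for $e_1$.
\end{proof}

\begin{pp}[Verification of Example \ref{example}] \label{verify}
Let $L = \bQ(\theta)$ and $\chi(\sigma) = \chi'(\sigma) = 1/3$. Take $(t^+, t^-) = (0, 7)$ and $(t'^+, t'^-) = (1, 8)$, with the linear $u$ whose roots are listed in the example. The fibers are
\[
\begin{gathered}
F(x, 0) = F(x, 8) = x^3 - 7x^2 + 14x - 7, \\
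F(x, 1) = x^3 + 7x^2 + 14x + 7, \qquad F(x, 7) = x^3 + 7x^2 - 28x + 7,
\end{gathered}
\]
of discriminants $7^2$, $7^2$, and $7^2 \cdot 43^2$. The prime $43$ and the real place split in $L$. No reduction of the curve contains a line $x = \xi$. Indeed, the remainder of $F(\xi, t)$ modulo $t(t-1)(t-7)(t-8)$ would vanish; its coefficient of $t^3$ forces $\xi = 0$, and then it equals $-7 - 2t(t-8) \neq 0$. Modulo $7$, all four cubics become $x^3$, and $\partial F/\partial t$ is nonzero at $(0, 0)$ and $(0, 1)$.

Proposition \ref{local} therefore applies at every place, and only $2$ and $3$ can contribute. The labelings of the fibers over $0$ and $8$ agree. Since $3\theta - 2\sigma\theta$ is congruent to $\theta$ modulo $2$ and to $\sigma\theta$ modulo $3$, we get $z_2 = 0$, while $z_3$ has class $\chi$ by Lemma \ref{shift}. The prime $3$ is inert in $L$, so $\langle a, a' \rangle = \chi(\Frob_3) \neq 0$.
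\end{pp}

\section{Assembling the curves from local models} \label{global}

We adopt the notation of Theorem \ref{main}, write $M = \bigoplus_{k = 1}^r \bZ/n_k\bZ$, and set $m_{2k-1} = m_{2k} = n_k$. Our aim is a curve with $2r$ marked pairs of orders $m_1, \dotsc, m_{2r}$ whose labelings agree wherever two fibers meet, except at one place for each $k$. We first choose the field, then the marked values, and then the fibers.

\begin{pp}[The cyclic field] \label{field}
Set $B = (4r + 1)n^2$. Choose a prime $q > B$ that splits completely in $K$ and in $\bQ(\mu_{2n}, \ell^{1/n} : \ell \le B)$. Let $L_0$ be the subfield of $\bQ(\mu_q)$ of degree $n$, and set $L = KL_0$. The extension $L/K$ is cyclic of degree $n$, totally ramified above $q$, and unramified elsewhere. Since $-1$ and the primes $\ell \le B$ are $n$-th powers modulo $q$, the infinite places and the places above these $\ell$ split completely in $L$.

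Fix a generator $\sigma$ of $G = \Gal(L/K)$. For $1 \le j \le 2r$, let $\chi_j$ be the character with $\chi_j(\sigma) = 1/m_j$, and let $L_j$ be its field. Ramification at $q$ shows that $L_0$ is linearly disjoint from the Galois closure of $K$. We may therefore choose distinct primes $\ell_1, \dotsc, \ell_r > B$, different from $q$, that split completely in $K$ and have Frobenius $\sigma$ in $L_0$. We fix one place $v_k$ of $K$ above each $\ell_k$.
\end{pp}

\begin{pp}[The marked values] \label{values}
For every prime $\ell \le B$, choose a monic $h_\ell \in t\bZ[t]$ of degree $d - 1$ that is separable modulo $\ell$, and set
\[
F_\ell = (x - \ell)(x - 2\ell) \cdots (x - n\ell) + x^{n-1}t^d + h_\ell(t) \in \cF(\bZ).
\]
The polynomial $F_\ell(x, 0)$ has $n$ distinct roots in $\bZ_\ell$, and hence so does $F_\ell(x, t_0)$ for every $t_0$ that is $\ell$-adically close to $0$.

Let $I = \{1, \dotsc, 2r\} \times \{\pm\}$. For $i = (j, \pm)$ we write $t_i = t_j^\pm$, $L_i = L_j$, and so on. By the Chinese remainder theorem, there are $4r$ distinct integers $t_i$ such that
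\begin{enumerate}[label={(\roman*)}]
\item for every prime $\ell \le B$, each $t_i$ is divisible by $\ell$ and $F_\ell(x, t_i)$ splits over $\bZ_\ell$;
\item $t_j^+ \equiv t_j^- \equiv j \bmod q^2$ for every $j$;
\item $\ell_k$ divides $t_{2k-1}^+ - t_{2k}^+$ exactly once, and no other two of the $t_i$ are congruent modulo $\ell_k$.
\end{enumerate}
Set $T = \prod_{i \in I}(t - t_i)$, and let $S$ be the set of places that divide the discriminant of $T$. It contains the places above $q$, above the $\ell_k$, and above the $\ell \le B$.
\end{pp}

\begin{pp}[Curves with given fibers] \label{interpolate}
Let $\cN$ be the affine space of tuples $N = (N_i)_{i \in I}$ of monic polynomials of degree $n$ in $x$. Over a field of characteristic $0$, let $F_N$ be the polynomial of degree $< 4r$ in $t$ with $F_N(x, t_i) = N_i$ for all $i$. It is monic of degree $n$ in $x$ and depends continuously on $N$. Division by $T$ shows that the $F \in \cF$ with $F(x, t_i) = N_i$ for all $i$ are precisely the
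\[
F = F_N + TH \qquad \text{with} \quad H \in \cH,
\]
where $\cH$ is the affine space of polynomials of degree $< n$ in $x$ and $\le d - 4r$ in $t$ in which $x^{n-1}t^{d - 4r}$ has coefficient $1$. This identifies $\cF_K$ with $\cN_K \times \cH_K$. From now on, admissibility refers to all the $4r$ values $t_i$.
\end{pp}

\begin{lemma} \label{adjust}
Let $v$ be a finite place with $\#\bF_v > B$, and let $N \in \cN(\cO_v)$ be such that $F_N$ is integral. Suppose that for each $i$, either $N_i$ is separable modulo $\fm_v$ or $t_i$ is a simple root of $T$ modulo $\fm_v$. Then $F_N + TH$ is admissible at $v$ for some $H \in \cH(\cO_v)$.
\end{lemma}

\begin{proof}
We try $H = x^{n-1}t^{d-4r} + c$ and count the bad $c \in \bF_v$. There are at most $4rn$ geometric points $(\xi, t_i)$ on the marked fibers, and they do not depend on $c$. At each of them, either $\partial F/\partial x \neq 0$, or $\partial F/\partial t$ is an affine function of $c$ with the nonzero slope $T'(t_i)$. If the special fiber contains a line $x = \xi$, then $\xi$ is a root of $N_1^+$, and each such $\xi$ works for at most one $c$. By Lemma \ref{integral}, at most $(4r+1)n \le B$ values of $c$ are bad.
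\end{proof}

\begin{pp}[The local models] \label{models}
For each $v \in S$, we choose an admissible $F_v \in \cF(\cO_v)$ and monic $u_{i, v} \in (\cO_{L_i} \otimes_{\cO_K} \cO_v)[x]$ of degree $n/m_i$ with $\Nm(u_{i, v}) = F_v(x, t_i)$.
\begin{enumerate}[label={(\arabic*)}]
\item \label{model-1} \emph{The places above a prime $\ell \le B$.} We take $F_v = F_\ell$. The $u_{i, v}$ exist because $v$ splits in $L$ and $F_\ell(x, t_i)$ splits over $\cO_v$. The reduction is
\[
x^n + x^{n-1}t^d + h_\ell(t).
\]
Its $t$-derivative along $t = 0$ is the constant $h_\ell'(0) \neq 0$. Hence the special fiber is smooth above $t = 0$ and contains no line $x = \xi$, so $F_v$ is admissible.

If $\ell \mid n$, then the entire special fiber is smooth. Indeed, the $x$-derivative is $-x^{n-2}t^d$, so an affine singular point would have $x = 0$ and $h_\ell(t) = h_\ell'(t) = 0$. Besides $Q$, the only point at infinity is $x = s = 0$, and there the equation $s^dx^n + x^{n-1} + s^dh_\ell(1/s)$ has the linear term $s$.

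\item \label{model-2} \emph{The places above $q$.} Here $K_v = \bQ_q$ and $L \otimes_K K_v = \bQ_q(\varpi^{1/n})$ for a uniformizer $\varpi$. The quadratics $(t - t_j^+)(t - t_j^-)$ are pairwise coprime modulo $q$, so some $\Psi \in \bZ_q[t]$ of degree $< 4r$ satisfies
\[
\Psi \equiv \varpi + t - t_j^+ \mod (t - t_j^+)(t - t_j^-) \qquad \text{for every $j$.}
\]
We take $F_v = x^n - \Psi + Tx^{n-1}t^{d-4r}$. Each $\Psi(t_i)/\varpi$ lies in $1 + q\bZ_q$, so is an $n$-th power. Therefore $F_v(x, t_i) = x^n - \Psi(t_i)$ is the minimal polynomial of a uniformizer $\theta_i$ of $L \otimes_K K_v$, and we take $u_{i, v} = \Nm_{L/L_i}(x - \theta_i)$. Modulo $q$, the $t$-derivative of $F_v$ along $t = t_i$ is $-1$, so $F_v$ is admissible as in \ref{model-1}.

\item \label{model-3} \emph{The remaining places of $S$ other than the $v_k$.} These are unramified in $L$. The discriminant of the characteristic polynomial is a nonzero polynomial function of degree $n(n-1) < \#\bF_v$ on any \'{e}tale $\bF_v$-algebra of degree $n$. Hence some $\theta \in \cO_L \otimes \cO_v$ has a characteristic polynomial $N_v$ that is separable modulo $\fm_v$. We take $u_{i, v} = \Nm_{L/L_i}(x - \theta)$ for every $i$. All their norms equal $N_v$, so the interpolating polynomial is $N_v$ itself, and Lemma \ref{adjust} supplies $F_v$.

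\item \label{model-4} \emph{The place $v_k$.} We choose the $u_{i, v}$ as in \ref{model-3}, except for the two values that are congruent at $v_k$. For these, we choose $\theta_1, \dotsc, \theta_{n/n_k} \in \cO_{L_{2k}} \otimes \cO_v$ whose $n$ conjugates are distinct modulo $\fm_v$, as is possible by the same argument, and we set
\[
u_{2k-1, v}^+ = (x - \theta_1)\prod_{b \ge 2}(x - \theta_b) \qquad \text{and} \qquad u_{2k, v}^+ = (x - \sigma^{-1}\theta_1)\prod_{b \ge 2}(x - \theta_b).
\]
These two polynomials have the same norm. The interpolating polynomial is therefore integral by the Chinese remainder theorem, and Lemma \ref{adjust} supplies $F_v$.
\end{enumerate}
\end{pp}

We fix an embedding $K \subset \bC$. By a \emph{congruence class} in $\cH(\cO_K)$ we mean a fiber of the reduction map modulo a nonzero ideal.

\begin{prop}[Theorem \ref{main}~\ref{main-a}] \label{assemble}
For every dense Zariski open $V \subset \cN_\bC$, there are an $N \in \cN(K) \cap V$ and a congruence class $\Omega \subset \cH(\cO_K)$ with the following property. For every $H \in \Omega$ such that $F = F_N + TH$ defines a smooth curve,
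\begin{enumerate}
\item \label{assemble-a} $F$ is admissible at every finite place, and $J$ has good reduction at every $v \mid n$;
\item \label{assemble-b} there are marked pairs $(\chi_j, t_j^\pm, u_j^\pm)$ whose classes $a_1, \dotsc, a_{2r}$ lie in $\Sha(J)$ and generate an orthogonal direct summand isometric to $M \oplus \Hom(M, \bQ/\bZ)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $v \in S$, divide $F_v$ by $T$ to get $F_v = R_v + TH_v$ with $R_v$ and $H_v$ integral. Choose monic $u_i \in \cO_{L_i}[x]$ of degree $n/m_i$ that are so close to the $u_{i, v}$ that, with $N_i = \Nm(u_i)$,
\[
u_i \equiv u_{i, v} \qquad \text{and} \qquad F_N \equiv R_v \quad \bmod \fm_v \qquad \text{for every $v \in S$.}
\]
The tuples $(u_i)$ that qualify contain a coset of a finite index subgroup of $\prod_i \cO_{L_i}^{n/m_i}$. They are thus Zariski dense in $\prod_i (L_i \otimes_K \bC)^{n/m_i}$, which the norm maps onto $\cN(\bC)$. We may therefore also require that $N \in V$ and that $\prod_i N_i$ be separable.

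The polynomial $F_N$ is integral outside $S$ as well. Let $S'$ be the finite set of places outside $S$ that divide the discriminant of $\prod_i N_i$. For $v \in S'$, let $H_v$ be given by Lemma \ref{adjust}. We set
\[
\Omega = \{ H \in \cH(\cO_K) \;:\; H \equiv H_v \bmod \fm_v \ \text{ for every } v \in S \cup S' \}.
\]
\begin{enumerate}
\item Admissibility depends only on the reduction of $F$, so it holds at $S \cup S'$. At the other finite places, the $N_i$ are separable and pairwise coprime modulo $\fm_v$, so it holds by Lemma \ref{integral}. For $v \mid n$ the special fiber is smooth by \S\ref{models}~\ref{model-1}.

\item Fix $j < j'$. We apply Proposition \ref{local} to the $j$-th and the $j'$-th marked pairs. Its part \ref{local-a} applies at the infinite places and at the places of type \ref{model-1}. Its part \ref{local-c} applies at the places of type \ref{model-2}. Its part \ref{local-b} applies everywhere else. In particular, all the $a_j$ lie in $\Sha(J)$.

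For a finite $v \notin S$, the sum that defines $z_v$ is empty. For $v$ of type \ref{model-3}, the roots of each marked fiber are the reductions of the $\tau\theta$ with $\tau \in G$, and the labels of $\tau\theta$ are $\chi_j(\tau)$ and $\chi_{j'}(\tau)$. Hence $e_{Y_v^{\eps, \eps'}} = e_G$ and $z_v = 0$. For $v = v_k$, the sum is empty unless $(j, j') = (2k-1, 2k)$, in which case $z_v = e_{Y_v^{+, +}} - e_G$. The root $\sigma^c\theta_b$ has the labels $(c/n_k, c/n_k)$ if $b \ge 2$ and the labels $(c/n_k, (c+1)/n_k)$ if $b = 1$. By Lemma \ref{shift}, the local term is $-\chi_{2k}(\sigma) = -1/n_k$. In conclusion, for $j < j'$,
\[
\langle a_j, a_{j'} \rangle = \begin{cases} -1/n_k, & \text{if $(j, j') = (2k-1, 2k)$,} \\ 0, & \text{otherwise.} \end{cases}
\]
Since $m_ja_j = 0$, the $a_j$ define a homomorphism $\bigoplus_j \bZ/m_j\bZ \ra \Sha(J)$. The Cassels--Tate pairing is alternating, so its pullback is isometric to the standard nondegenerate pairing on $M \oplus \Hom(M, \bQ/\bZ)$. Consequently, the homomorphism is injective, and $\Sha(J)$ is the direct sum of the image and its orthogonal complement. \qedhere
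\end{enumerate}
\end{proof}

\section{Galois images and flat cohomology} \label{final}

We keep the notation of \S\ref{global}. Let $U \subset \cF_K$ be the open locus of smooth curves, and for $N \in \cN$ let $U_N \subset \cH$ be its fiber. We first check that prescribing the $4r$ fibers does not shrink the monodromy.

\begin{lemma} \label{slice}
There is a dense Zariski open $V \subset \cN_\bC$ such that for every $N \in V(\bC)$, the family of curves over $U_N(\bC)$ has monodromy group $\Sp_{2g}(\bZ)$.
\end{lemma}

\begin{proof}
By Proposition \ref{full}, it suffices to make $\pi_1(U_N(\bC)) \ra \pi_1(U(\bC))$ surjective. Over a suitable $V$, the map $U \ra \cN$ is a topological fibration with connected fibers. The fundamental group of the preimage of $V$ surjects onto $\pi_1(U(\bC))$, so the image of $\pi_1(U_N(\bC))$ is a normal subgroup.

By Lemma \ref{discriminant}, the complement $\Delta$ of $U_\bC$ is an irreducible hypersurface. It dominates $\cN_\bC$: for any $N$ and any affine point at which $T \neq 0$, the coefficients of $1$, $x$, and $t$ in $H$ can be chosen to make $F_N + TH$ singular at that point. After shrinking $V$, generic smoothness ensures that $\{N\} \times \cH_\bC$ meets $\Delta$ transversally at some smooth point. Our normal subgroup then contains a loop around $\Delta$, and the conjugates of such a loop generate $\pi_1(U(\bC))$.
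\end{proof}

\begin{prop}[Theorem \ref{main}~\ref{main-b}] \label{image}
Let $V$ be as in Lemma \ref{slice}, and let $N$ and $\Omega$ be as in Proposition \ref{assemble}. For all $H \in \Omega$ outside a set of density $0$, the curve defined by $F_N + TH$ is smooth and the Galois image of its Jacobian contains $\Sp_{2g}(\wh{\bZ})$. These curves fall into infinitely many $\ov{K}$-isomorphism classes.
\end{prop}

\begin{proof}
We use the following theorem of Landesman, Swaminathan, Tao, and Xu \cite[Thm.~1.1]{LSTX19}. Consider a principally polarized abelian scheme over a dense open of $\bA^e_K$ whose arithmetic monodromy group $\Pi$ is open in $\GSp_{2g}(\wh{\bZ})$. For a density $1$ subset of $\cO_K^e$, ordered by an archimedean norm, the Galois image of the fiber has index $\delta_K$ in $\Pi$. Here $\delta_K = 1$ if $K \neq \bQ$, and $\delta_\bQ$ is the index of the closed commutator subgroup of $\Pi$ in $\Pi \cap \Sp_{2g}(\wh{\bZ})$.

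For the Jacobian over $U_N$, the group $\Pi$ contains $\Sp_{2g}(\wh{\bZ})$ by Lemma \ref{slice}, and its multiplier is the cyclotomic character. Hence $\Pi$ is open, and it is all of $\GSp_{2g}(\wh{\bZ})$ if $K = \bQ$. Since $g \ge 3$, the group $\Sp_{2g}(\bZ)$ is perfect, so $\delta_K = 1$ in all cases. The first claim follows because $\Omega$ has positive density.

The monodromy is infinite, so the parameters that give a fixed $\ov{K}$-isomorphism class lie in a proper closed subset of $\cH_K$. Finitely many such subsets contain a density $0$ subset of $\Omega$.
\end{proof}

It remains to lift our classes to flat cohomology.

\begin{prop}[Theorem \ref{main}~\ref{main-c}] \label{flat}
In the setting of Proposition \ref{assemble}, every $a_j$ lifts to an element of $\Sel_n J \cap H^1_\fppf(\cO_K, \cJ[n])$.
\end{prop}

\begin{proof}
We use the notation of \S\ref{marked} for the $j$-th marked pair. Let $P \in J(L)$ be the class of $n\fd$, and choose a $P' \in J(\ov{K})$ with $nP' = P$. By \eqref{a-d}, $n\alpha = \partial P$, so $\xi = \alpha - \partial P'$ is a $J[n]$-valued cocycle. Its class lifts $a_j$, and hence lies in $\Sel_n J$.

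Let $v$ be a finite place. In the proof of Proposition \ref{local} we wrote $\alpha|_{\Gamma_v} = \partial \beta_v$, where $\beta_v$ is a point of $\cP$ over the integers of an extension of $K_v$ (and $\beta_v = 0$ if $v$ splits). By admissibility, $P$ is also such a point. Thus, $\xi|_{\Gamma_v} = \partial(\beta_v - P')$ is the Kummer cocycle of
\[
n\beta_v - P \in \cP(\cO_v).
\]
The N\'{e}ron property maps $\cP$ into $\cJ^0_{\cO_v}$. Since $J$ has good reduction at the places dividing $n$, multiplication by $n$ on $\cJ^0$ is faithfully flat, see \cite[App.~B]{Ces16}. The class of $\xi$ therefore comes from $H^1_\fppf(\cO_v, \cJ[n])$. By \cite[Thm.~1.1~(a)(i)]{Ces16}, a class in $H^1(K, J[n])$ with this property at every finite $v$ lies in $H^1_\fppf(\cO_K, \cJ[n])$.
\end{proof}

Propositions \ref{assemble}, \ref{image}, and \ref{flat} together prove Theorem \ref{main}.

\appendix

\section{Divisors on a model with integral fibers} \label{divisors}

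\begin{pp}[Good divisors] \label{good}
Let $\fo$ be a discrete valuation ring with fraction field $k$, maximal ideal $\fm$, and valuation $v$. Let $\cC$ be a flat projective $\fo$-curve that has geometrically integral fibers, a section, and a smooth generic fiber with Jacobian $J$. By \cite[\S8.1, Prop.~4; \S8.2, Thm.~1; \S8.4, Prop.~2; \S9.2]{BLR90}, $\cP = \Pic^0_{\cC/\fo}$ is a smooth separated group scheme with connected fibers, and $\cP(\fo) \subset J(k)$ is the group of line bundles of degree $0$ on $\cC$. This setup is stable under extension of $\fo$.

We call a divisor on $\cC_k$ \emph{good} if the closure of its support lies in the smooth locus $\cC^{\mathrm{sm}}$. This locus is regular, so a good divisor of degree $0$ has its class in $\cP(\fo)$, and good divisors $E$ and $E'$ with disjoint supports have an intersection number $(E \cdot E')$.
\end{pp}

\begin{lemma} \label{moving}
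In \ref{moving-b} and \ref{moving-c} below, let $E = \dv h$ and $E'$ be good divisors of degree $0$ with disjoint supports.
\begin{enumerate}
\item \label{moving-a} Every element of $\cP(\fo)$ is the class of a good divisor whose closure avoids a given finite set $W$ of closed points of the special fiber.
\item \label{moving-b} One has $v(h(E')) = (E \cdot E')$.
\item \label{moving-c} If the support of $E'$ reduces to a single rational point that is not on the closure of $E$, then $h(E') \in 1 + \fm$.
\end{enumerate}
\end{lemma}

\begin{proof}
For \ref{moving-a}, enlarge $W$ so that it is nonempty and contains the singular points of the special fiber. By projectivity, $W$ lies in an affine open, so a given line bundle is trivial on a neighborhood of $W$. A trivialization defines a Cartier divisor that avoids $W$. This divisor lies in $\cC^{\mathrm{sm}}$ and has no vertical component.

For the rest, scaling $h$ does not change $h(E')$. Since the special fiber is integral, we may scale $h$ to be a unit at its generic point. The divisor of $h$ on $\cC^{\mathrm{sm}}$ is then the closure of $E$, which gives \ref{moving-b}. In \ref{moving-c}, $h$ is a unit at the point in question, and $h(E')$ reduces to its value there raised to the power $\deg E' = 0$.
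\end{proof}

\begin{lemma} \label{vanishing}
Suppose that $k$ is a finite extension of $\bQ_q$ for a prime $q$.
\begin{enumerate}
\item \label{vanishing-a} One has $H^1(\Gal(k^\nr/k), \cP(\fo^\nr)) = 0$.
\item \label{vanishing-b} If $k'/k$ is Galois of degree prime to $q$, with ring of integers $\fo'$ and residue field $\bF'$, then
\[
H^1\left(\Gal(k'/k), \Ker(\cP(\fo') \ra \cP(\bF'))\right) = 0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The group in \ref{vanishing-a} injects into $H^1_{\text{\'{e}t}}(\fo, \cP)$, which equals $H^1(\fo/\fm, \cP)$ by \cite[11.7]{Gro68} and vanishes by Lang's theorem \cite[Thm.~2]{Lan56}. In \ref{vanishing-b}, the kernel is a pro-$q$ group.
\end{proof}

\section{The monodromy of the family} \label{monodromy}

In this appendix we work over $\bC$ with the family $\cF$ of \S\ref{curves}, where $n \ge 3$ and $d \ge 5$ is odd. We let $\Delta \subset \cF$ be the locus of singular curves, $U$ its complement, and $C_\eta$ the generic curve.

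\begin{lemma} \label{discriminant}
The locus $\Delta$ is an irreducible hypersurface. Its general member has a single singular point, a node, and a small loop around it acts on homology by the transvection along the vanishing cycle.
\end{lemma}

\begin{proof}
Singular points lie in $\bA^1 \times \bP^1$. The tangent vectors $\dot{F}$ of $\cF$ include all the polynomials of bidegree at most $(1, d)$, so they separate points and tangent directions there. Hence
\[
\Sigma = \{(F, P) \;:\; C_F \text{ is singular at } P\}
\]
is an affine bundle over $\bA^1 \times \bP^1$, irreducible of dimension $\dim \cF - 1$. The coefficient of $xt$ is free, so $P$ is a node on a dense open of $\Sigma$. On this open, $\Sigma \ra \cF$ is an immersion with tangent hyperplane $\{\dot{F} : \dot{F}(P) = 0\}$. Thus, $\Delta$ is an irreducible hypersurface, and its general member has only nodes. The tangent hyperplane of $\Delta$ determines $P$, so there is only one node. A transversal direction has $\dot{F}(P) \neq 0$, so the Picard--Lefschetz formula applies.
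\end{proof}

\begin{lemma} \label{picard}
The group $\Pic(C_\eta)$ is torsion free, and the canonical class is not divisible by $2$ in it.
\end{lemma}

\begin{proof}
Let $\cX \subset \cF \times \bA^2$ be the affine part of the universal curve. Solving its equation for $c_{0, 0}$ shows that $\cX$ is an affine space, so $\Pic(\cX_\eta) = 0$. Containing a given line $x = \xi$ imposes $d + 1$ independent conditions on $F$. By Lemma \ref{integral}, the fibers of the flat map $\cX \ra \cF$ are therefore integral away from codimension $2$. The divisor on $\cX$ of a unit of $\cX_\eta$ is then pulled back from $\cF$, so every such unit lies in $\bC(\cF)^\times$.

The complement of $\cX_\eta$ in $C_\eta$ consists of $Q$ and of a closed point $R$ of degree $n - 1$, cut out on $t = \infty$ by a generic monic polynomial. It follows that $\Pic(C_\eta) = \bZ Q \oplus \bZ R$. The lines $x = \infty$ and $t = \infty$ cut out $dQ$ and $Q + R$, so, by adjunction, the canonical class is
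\[
(n-2)d\,Q + (d-2)(Q + R).
\]
Its coefficient of $R$ is odd.
\end{proof}

\begin{prop} \label{full}
The monodromy group of the family of curves over $U$ is $\Sp_{2g}(\bZ)$.
\end{prop}

\begin{proof}
We use the following consequence of Janssen's results \cite{Jan83}, see \cite[Thm.~3]{Bea86}. Let $\Lambda$ be a unimodular symplectic lattice, let $\Theta \subset \Lambda$ be a generating set, and let $\Pi$ be the group generated by the transvections along the elements of $\Theta$. Suppose that $\Theta$ is a single $\Pi$-orbit and contains six elements with intersection diagram $E_6$. Then $\Pi = \Sp(\Lambda)$, unless $\Pi$ preserves a quadratic refinement of the pairing on $\Lambda/2\Lambda$.

Let $\Lambda$ be the first homology of a smooth fiber, and let $\Theta$ be the set of vanishing cycles. By Lemma \ref{discriminant}, $\Pi$ is the monodromy group and $\Theta$ is a single orbit up to sign. The member
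\[
x^3 + t^4 + x^2t^d \quad \text{if $n = 3$,} \qquad \qquad x^n + x^3 + t^4 + x^{n-1}t^d \quad \text{if $n > 3$}
\]
of $\cF$ has an $E_6$ singularity at the origin. The family $\cF$ is versal for this singularity because the coefficients of the $x^at^b$ with $a \le 1$ and $b \le 2$ are free. Hence $\Theta$ contains an $E_6$ configuration. Two adjacent elements of this configuration give transvections that generate $\mathrm{SL}_2(\bZ)$ on their span, so the sign ambiguity disappears.

If $\Theta$ did not generate $\Lambda$, then, for some prime $\ell$, a nonzero element of $\Lambda/\ell\Lambda$ would be orthogonal to $\Theta$, and hence $\Pi$-invariant. It would define a Galois invariant divisor class of order $\ell$ on the geometric generic curve. Likewise, a $\Pi$-invariant quadratic refinement would define a Galois invariant theta characteristic, see \cite{Mum71}. Since $C_\eta$ has the rational point $Q$, Galois invariant classes come from $\Pic(C_\eta)$. Lemma \ref{picard} therefore excludes both possibilities.
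\end{proof}

\end{document}
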